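\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\e}{\mathsf e}
\newcommand{\w}{\mathsf w}
\newcommand{\X}{\mathsf X}
\newcommand{\one}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp threshold for the Boussinesq system]{The sharp stability threshold of the two-dimensional Couette flow for the Navier--Stokes--Boussinesq system via a good unknown}
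\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev stability threshold of the Couette flow with constant temperature for the Navier--Stokes--Boussinesq system on $\mathbb T\times\mathbb R$, when the viscosity and the thermal diffusivity both equal $\nu$. Inviscid damping and enhanced dissipation hold if the velocity and the temperature are perturbed by $\epsilon_0\nu^{1/3}$ in $H^m$, $m>4$. The largest size previously allowed for the temperature was $\nu^{2/3}$, due to Niu and Zhao. The proof rests on a null structure in the equation for $\omega+\pa_y\theta$ and on a normal form. Both exponents are optimal: in every Sobolev space, inviscid damping fails for some perturbation of size $\nu^{1/3-\kappa}$ of the velocity alone, and for some perturbation of that size of the temperature alone.
\end{abstract}
\maketitle

\section{Introduction}

We study the Navier--Stokes--Boussinesq system
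\begin{equation}\label{NSB}
\begin{cases}
\pa_tv+v\cdot\nabla v+\nabla p-\nu\Delta v=\vartheta e_2,\qquad \operatorname{div}v=0,\\
\pa_t\vartheta+v\cdot\nabla\vartheta-\nu\Delta\vartheta=0,
\end{cases}
\end{equation}
for $(x,y)\in\mathbb T\times\mathbb R$. Here $v$, $\vartheta$ and $p$ are the velocity, temperature and pressure, $e_2=(0,1)$, and $0<\nu\le1$. The opposite sign of the buoyancy force corresponds to $\vartheta\mapsto-\vartheta$.

The Couette flow $(y,0)$ with a constant temperature $\vartheta_s$ is a steady state. Write $v=(y,0)+u$ and $\vartheta=\vartheta_s+\theta$. In terms of $\omega=\pa_xu^2-\pa_yu^1$, the perturbation solves
\begin{equation}\label{pert}
\begin{cases}
\pa_t\omega+y\pa_x\omega+u\cdot\nabla\omega-\nu\Delta\omega=\pa_x\theta,\\
\pa_t\theta+y\pa_x\theta+u\cdot\nabla\theta-\nu\Delta\theta=0,\\
u=(-\pa_y\psi,\pa_x\psi),\quad\Delta\psi=\omega,\quad (u,\theta)|_{t=0}=(u_\ini,\theta_\ini).
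\end{cases}
\end{equation}
The threshold problem in $H^m$ is the following.

\smallskip
\emph{Find the smallest $\alpha$ and $\beta$ such that all solutions with $\|u_\ini\|_{H^m}\ll\nu^\alpha$ and $\|\theta_\ini\|_{H^m}\ll\nu^\beta$ obey the damping and dissipation estimates of the linearized equations.}
\smallskip

For $\theta=0$, Masmoudi and Zhao \cite{MZ} and Wei and Zhang \cite{WZ} proved $\alpha\le\frac13$. For \eqref{pert}, the first results \cite{DWZ,MZZ} had $\alpha=\frac12$, and Zhang and Zi \cite{ZZ} reached $(\alpha,\beta)=(\frac13,\frac56)$. Niu and Zhao \cite{NZ} then proved stability under the condition
\begin{equation}\label{NZcond}
\|u_\ini\|_{H^{m+1}}\le\epsilon_0\nu^{\frac13},\qquad\|\jb{\pa_x}\theta_\ini\|_{H^m}\le\epsilon_0\nu^{\frac23},\qquad m>5,
\end{equation}
and suggested that these sizes are optimal. Later work treats other domains \cite{CWY,CJLM,ZZZ}, always with $\beta\ge\frac23$.

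We show that the temperature can be as large as the velocity. Below, $F_0$ denotes the $x$-average of $F$ and $F_{\ne}=F-F_0$.

\begin{theorem}\label{thm1}
Let $m>4$. There are $\epsilon_0,c,C>0$, depending only on $m$, such that if $\operatorname{div}u_\ini=0$ and
\[
\|u_\ini\|_{H^m}\le\epsilon,\qquad\|\theta_\ini\|_{H^m}\le\epsilon_\theta,\qquad0<\epsilon_\theta\le\epsilon\le\epsilon_0\nu^{\frac13},
\]
then the solution of \eqref{pert} satisfies, for all $t\ge0$,
\begin{gather}
\|u^1_0\|_{H^1}\le C\epsilon,\qquad\|\theta_0\|_{H^1}\le C\epsilon_\theta,\label{est0}\\
\|u^1_{\ne}\|_{L^2}+(1+t)\|u^2\|_{L^2}\le C\Big(\frac\epsilon{1+t}+\epsilon_\theta\Big)e^{-c\nu^{1/3}t},\label{estID}\\
\|\omega_{\ne}\|_{L^2}\le C(\epsilon+t\epsilon_\theta)e^{-c\nu^{1/3}t},\qquad\|\theta_{\ne}\|_{L^2}\le C\epsilon_\theta e^{-c\nu^{1/3}t}.\label{estED}
\end{gather}
\end{theorem}

Neither exponent can be lowered, however smooth the data are.

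\begin{theorem}\label{thm2}
Let $m\ge1$ and $0<\kappa<\frac16$. For every sufficiently small $\nu$ there are a time $t_\nu\in[\frac12\nu^{-1/3},\nu^{-1/3}]$ and two smooth initial data, one with $\theta_\ini=0$ and one with $u_\ini=0$, each of which satisfies
\[
\|u_\ini\|_{H^m}+\|\theta_\ini\|_{H^m}\le\nu^{\frac13-\kappa},\qquad\|u^2(t_\nu)\|_{L^2}\ge\nu^{\frac13+\kappa}.
\]
\end{theorem}

For these data \eqref{estID} would give $\|u^2(t_\nu)\|_{L^2}\le C\nu^{2/3-\kappa}$, which is false for small $\nu$. Thus, for every $m>4$, the threshold for \eqref{est0}--\eqref{estED} is exactly
\[
\alpha=\beta=\tfrac13 .
\]

\begin{remark}
Taking $\epsilon=\epsilon_0\nu^{1/3}$ and $\epsilon_\theta=\epsilon_0\nu^{2/3}$, and decreasing $c$, we recover the main theorem of \cite{NZ} with less regularity than \eqref{NZcond} requires. At the new size $\epsilon_\theta=\epsilon_0\nu^{1/3}$ the vorticity can reach a size independent of $\nu$ before it decays; see Remark \ref{orderone}.
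\end{remark}

\begin{remark}
The case $\theta_\ini=0$ of Theorem \ref{thm2} concerns the Navier--Stokes equations. It shows that the exponent $\frac13$ in \cite{MZ,WZ} is optimal for inviscid damping in every Sobolev space. We do not know of an earlier proof of this. For instability at low regularity, where the critical exponent is $\frac12$, see \cite{LMZ}.
\end{remark}

\begin{remark}
Instability here means the failure of \eqref{estID}; we do not describe the solution after time $t_\nu$. We do not claim that $m>4$ is optimal. The equality of the viscosity and the diffusivity is used in \eqref{good} below, and we make no claim when they differ.
\end{remark}

\begin{remark}
The exponent $\frac13$ is also known to be sufficient for a stably stratified background with Richardson number greater than $\frac14$ \cite{Kn,RW}. That is a different regime: here the background has no stratification, and the vorticity grows linearly in time.
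\end{remark}

\subsection{Notation}
Put $T=\nu^{-1/3}\ge1$. We work in the coordinates $X=x-ty$, $Y=y$, with Fourier variable $K=(k,\eta)\in\mathbb Z\times\mathbb R$. Integrals in $K$ include the sum over $k$, and the Fourier transform is normalized so that products become convolutions. Set
\[
\xi=\eta-kt,\qquad\lambda=(k^2+\xi^2)^{1/2}.
\]
In these coordinates the Laplacian becomes the operator $\Delta_L$ with symbol $-\lambda^2$.

In a convolution we always write $K=P+Q$ and $J=\jb Q$. Subscripts refer to $P$ or $Q$, and quantities without a subscript refer to $K$. The bracket $\{F_1,F_2\}=\pa_xF_1\pa_yF_2-\pa_yF_1\pa_xF_2$ has the same form in $(X,Y)$, and
\begin{gather*}
\widehat{\{F_1,F_2\}}(K)=-\int(P\times Q)\hat F_1(P)\hat F_2(Q)\,dQ,\\
P\times Q=k_P\eta_Q-\eta_Pk_Q=k_P\xi_Q-\xi_Pk_Q=K\times Q.
\end{gather*}
An unlabelled norm is an $L^2$ norm. For fixed $\nu$ the system is globally well posed by the usual energy estimates. By approximation we may take the data in $H^\infty$.

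\subsection{The good unknown and the normal form}
Let $\mathcal D=\pa_t+y\pa_x+u\cdot\nabla-\nu\Delta$. Differentiating the temperature equation gives $\mathcal D\pa_y\theta=-\pa_x\theta-\{\pa_y\psi,\theta\}$. We add the vorticity equation and use $\{\theta,\theta\}=0$:
\begin{equation}\label{good}
\begin{gathered}
\mathcal D(\omega+\pa_y\theta)=-\{\phi,\theta\},\qquad\phi=\pa_y\psi+\theta=\theta-u^1,\\
\Delta\phi=\pa_y(\omega+\pa_y\theta)+\pa_x^2\theta .
\end{gathered}
\end{equation}
Two cancellations have occurred. The buoyancy term has disappeared, and $\Delta\phi$ does not contain $\pa_y^2\theta$.

Let $\gamma=\epsilon_\theta/\epsilon\in(0,1]$. Let $g$ and $f$ be $\omega+\pa_y\theta$ and $\theta/\gamma$, written in the coordinates $(X,Y)$. Then $U=(g,f)$ solves
\begin{equation}\label{sys}
\pa_tU+\cN(U,U)=\nu\Delta_LU,
\end{equation}
where, for pairs $U=(g,f)$ and $U'=(g',f')$,
\begin{equation}\label{Ndef}
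\begin{gathered}
\cN(U,U')=\big(\{\psi,g'\}+\gamma\{\phi,f'\},\ \{\psi,f'\}\big),\\
\hat\psi=\frac{-\hat g+i\gamma\xi\hat f}{\lambda^2},\qquad\hat\phi=\frac{-i\xi\hat g+\gamma k^2\hat f}{\lambda^2}.
\end{gathered}
\end{equation}

Let us explain informally what has been gained. In an echo, a mode with $\xi\approx0$ acts on the vertical gradient of the low frequencies. For the vorticity this gradient has size $\epsilon_\theta t^2$, which suggests the condition $\epsilon_\theta T^2\ll1$ of \eqref{NZcond}. In \eqref{sys} the gradients have size $\epsilon t$ only.

The price is the symbol $k\xi/\lambda^2$, whose absolute value has a logarithmically large time integral. This symbol is odd about the critical time, so we remove it by a quadratic normal form near $\xi=0$. The correction need not be small at top order. However, it vanishes at all frequencies on which it depends, and so the transformation can be inverted exactly.

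The combination $\omega+t\pa_x\theta$ is used for the linearized equations in \cite{CJLM}, and a different good unknown is used in \cite{MSZ}. Normal forms go back to Shatah \cite{Sh}, and ours resembles Alinhac's good unknown \cite{Al}. Time-dependent multipliers are standard in this subject \cite{BVW,DWZ,MZ}. The idea of a multiplier which also sees the resonances of neighbouring modes is taken from \cite{WZ}.

Theorem \ref{thm2} is proved with an echo chain. This mechanism is analysed in \cite{BM,DZ,Zi}, and nonlinear chains were constructed by Deng and Masmoudi \cite{DM} for the Euler equations and by Bedrossian \cite{Be} for the Vlasov equation. In our range each echo gains a power of $\nu^{-1}$, so a bounded number of echoes suffices. We control the errors in an analytic norm whose radius depends on the solution, a device due to Chemin \cite{Ch}.

\section{Multipliers and key lemmas}

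\subsection{Construction of the multipliers}
It suffices to prove Theorem \ref{thm1} for $m=4+10\delta$ with $0<\delta\le\frac1{20}$. Set
\[
s=m-1,\quad r=3+6\delta,\quad c=\frac\delta{600},\quad\e=e^{-ct/T},\quad\w=\jb{t/T}.
\]
Let $\w_K=\w$ if $k\ne0$, and $\w_K=1$ if $k=0$. The letter $j$ denotes a fixed exponent which may change from line to line. Note that $\w^j\e\ls1$ and $\jb t\le T\w$. In this section and the next, implicit constants depend only on $\delta$.

We measure a pair $U=(g,f)$ by
\[
[U](K)=\big(|\hat g|^2+\mu^2|\hat f|^2\big)^{1/2},\qquad\mu=\big(1+k^2+\eta^2/\jb t^2\big)^{1/2}.
\]
The weight $\mu$ is nonincreasing in time, and
\begin{equation}\label{elem}
\begin{gathered}
\mu\approx\jb k+\frac{|\xi|}{\jb t},\qquad\mu(K)\le2\mu(P)\mu(Q),\\
\jb t|k|\ls\lambda\jb K,\qquad|\xi|\ls T\w_K\jb K.
\end{gathered}
\end{equation}

The first multiplier treats modes away from their critical time. With $H(x)=\sgn(x)\log(1+|x|/T)$, put
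\[
G=\int_0^t\frac{|k|\,dt'}{T+|\eta-kt'|}=|H(\eta)-H(\xi)|.
\]
The second is concentrated at the times when $z=\eta/t$ is close to an integer. Put
\[
q(z)=\dist(z,\mathbb Z)^{-2\delta},\qquad h(z)=\int_0^{|z|}\Big(q-\int_0^1q\Big),\qquad M=\frac tT\,\e^2\frac{h(z)}{\jb{z-k}} .
\]
The functions $h$ and $M$ are bounded. For a small constant $\delta_1>0$, fixed in Lemma \ref{mult}, define
\[
A=\jb K^s\exp(-\delta G+\delta_1M+\e).
\]
The dissipation produced by $A$ is described by
\[
\rho=\e^2q(z)\frac{|z|}{\jb{z-k}},\qquad\mathfrak d=\frac{\lambda^2}{T^2}+\frac{T|k|}{T+|\xi|}+\rho+\e .
\]
We also use the more regular weights
\[
\sigma=1+\frac{T|k|}{T+|\xi|}+\frac{k^2}{T^2},\qquad\sigma_*=\sigma\one_{k\ne0}+\e\one_{k=0}.
\]
Write $\|U\|_A=\|A[U]\|$, with real inner product $(\cdot,\cdot)_A$, and $\|U\|_*=\|\sigma_*^{1/2}A[U]\|$.

\subsection{Basic properties of the multipliers}
We will often use
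\begin{equation}\label{tT}
\frac{t'|k|}{t'+|\xi|}\le\w\frac{T|k|}{T+|\xi|}\le\w\sigma\qquad\text{for }0<t'\le T\w .
\end{equation}

\begin{lemma}\label{mult}
If $\delta_1$ is small enough, the following hold.
\begin{enumerate}
\item[(i)] $T(\nu\lambda^2-\pa_t\log A)\gtrsim\mathfrak d$.
\item[(ii)] $\w_K^{-2\delta}\jb K^{s-2\delta}\ls A\ls\jb K^s$. If $|K|\le2|P|$, then $A(K)\ls J^{4\delta}\w_QA(P)$.
\item[(iii)] $\e\sigma\le\sigma_*\ls\mathfrak d$ and $\mu|M|\ls\sigma$. Moreover $\sigma(K)\ls J^2\w_Q\sigma(P)$, and likewise with $P$ and $K$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\pa_tz=-z/t$ and $z-k=\xi/t$. Hence, by \eqref{tT},
\[
-T\pa_tM=\rho+O\Big(\e^2\Big(\frac{|z|}{\jb{z-k}}+\w\Big)\Big)=\rho+O\Big(\e+\frac{T|k|}{T+|\xi|}\Big).
\]
For small $\delta_1$ the error is absorbed by $T\pa_t(\delta G-\e)=\delta\frac{T|k|}{T+|\xi|}+c\e$. Since $T\nu=T^{-2}$, this proves (i).

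Since $H'(x)=(T+|x|)^{-1}$,
\begin{equation}\label{H1}
|H(x+y)-H(x)|\le2\log(1+|y|/T).
\end{equation}
Thus $e^G\le(1+|k|t/T)^2$. By \eqref{elem}, also $e^{|G(K)-G(P)|}\ls J^4\w_Q^2$. This gives (ii).

If $k\ne0$, then $\mathfrak d\ge\frac12$, as one sees by distinguishing $|\xi|\le T$ from $|\xi|>T$. Hence $\sigma_*\ls\mathfrak d$. By \eqref{elem} and \eqref{tT},
\[
\mu|M|\ls\w\e^2\Big(1+\frac{t|k|}{t+|\xi|}\Big)\ls\sigma .
\]
The last assertion follows from \eqref{elem} and
\[
\frac{T|k|}{T+|\xi|}\le\frac{T|k_P|}{T+|\xi_P|}\Big(1+\frac{|\xi_Q|}T\Big)+|k_Q|.\qedhere
\]
\end{proof}

For the solution $U$, define
\[
\Xi=\mu|\hat\psi|+|\hat\phi|,\qquad\cU=[U]+\one_{\lambda<1/2}|\hat u_0^1|,\qquad\mathfrak r(P,Q)=|P\times Q|\,\Xi(Q).
\]

\begin{lemma}\label{ell}
We have $\lambda\Xi\ls\cU$, and hence $|Q|\Xi(Q)\ls J\cU(Q)$. Moreover,
\begin{equation}\label{rate}
\mathfrak r\ls\Big(|k_P|+\frac{|\xi_P||k_Q|}{\lambda_Q}\Big)\cU(Q),\qquad\mathfrak r\ls J\min\{\mu(P),\mu(K)\}\,\cU(Q).
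\end{equation}
\end{lemma}

\begin{proof}
If $\lambda\ge\frac12$, then $\mu\ls\lambda$, and \eqref{Ndef} gives
\[
\lambda\Xi\le\Big(\frac\mu\lambda+1\Big)|\hat g|+2\mu|\hat f|\ls[U].
\]
If $\lambda<\frac12$, then $k=0$, $\mu\approx1$, $\lambda|\hat\psi|=|\hat u^1_0|$ and $\lambda|\hat\phi|=|\hat g|$. Next, $|Q|\le J\lambda_Q$ for every $Q$. The first bound in \eqref{rate} follows from $|P\times Q|\le|k_P||\xi_Q|+|\xi_P||k_Q|$. The second follows from the first, \eqref{elem}, and $P\times Q=K\times Q$.
\end{proof}

\subsection{Nonlinear interaction}
Until the end of Section \ref{sec3} we work on a time interval on which
\begin{equation}\label{boot}
\|\jb K^r\cU\|_{L^2(k=0)}\le a,\qquad\|\jb K^r\cU\|_{L^2(k\ne0)}\le a\e^5,\qquad aT\le1 .
\end{equation}
Implicit constants do not depend on $a$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{L1}
\|J^{2+5\delta}\w_Q^j\,\cU\|_{L^1}\ls a,\qquad\w^j\|J^{2+5\delta}\cU\|_{L^1(k_Q\ne0)}\ls a\e^4 .
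\end{equation}

Call a kernel $\Pi(P,Q)\ge0$ \emph{admissible} if it vanishes for $k_P=k_Q=0$ and
\[
\Pi\ls J^{2+5\delta}\w_Q^j\,\cU(Q)\,\sigma(P)^{1/2}\sigma(K)^{1/2}.
\]
For such a kernel and $F_1,F_2\ge0$, Young's inequality gives
\begin{equation}\label{schur}
\iint\Pi\,F_1(P)F_2(K)\ls a\|\sigma_*^{1/2}F_1\|\,\|\sigma_*^{1/2}F_2\|.
\end{equation}
Indeed, if $k_Q=0$ then $k_P=k\ne0$, so $\sigma=\sigma_*$ at both frequencies. If $k_Q\ne0$, the loss $\e^{-1}$ is covered by \eqref{L1}. By Lemma \ref{mult}(iii),
\begin{equation}\label{split}
\sigma(P)+\sigma(K)\ls J\w_Q\,\sigma(P)^{1/2}\sigma(K)^{1/2}.
\end{equation}

We decompose $\cN=\cN(U,U)$ as
\[
\cN=\cT U+\mathcal S+\cN^R .
\]
The first two terms contain the interactions in which the stream function ($\psi$ or $\phi$) has the smallest of the three frequencies. There we call this frequency $Q$, so that $|Q|\le\min\{|P|,|K|\}$. The operator $\cT$ is this part of $\{\psi,\cdot\}$, acting on both components, and $\mathcal S$ is this part of $(\gamma\{\phi,f\},0)$.

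In the remainder $\cN^R$ we call $P$ the frequency of the stream function, so that $|Q|\le2|P|$. In all three terms $|K|\le2|P|$, and the kernel vanishes if $k_P=k_Q=0$. In $\cN^R$ this forces $\lambda_P\ge\frac12$. Lemma \ref{ell} and \eqref{elem} now give, for any pair $U'$,
\begin{align}
[\cT U'](K)&\ls\int\mathfrak r\,[U'](P),\qquad[\mathcal S](K)\ls\int J\cU(Q)[U](P),\label{Tb}\\
[\cN^R](K)&\ls\int\Big(J+\frac{|\xi_Q||k_P|}{\lambda_P}\Big)\cU(Q)[U](P).\label{Rb}
\end{align}
Each integral is taken over the corresponding region.

\begin{lemma}\label{transport}
For every pair $V$,
\[
|(\cT V,V)_A|\ls a\|V\|_*^2,\qquad|(\mathcal S,V)_A|\ls a\|U\|_*\|V\|_* .
\]
\end{lemma}

\begin{proof}
The second bound follows from \eqref{Tb}, Lemma \ref{mult}(ii) and \eqref{schur}.

For the first, let $v$ be a component of $V$, and let $w\in\{A,A\mu\}$ be its weight. The region of integration is invariant under $(Q,P,K)\mapsto(-Q,K,P)$, and $\psi$ is real. Symmetrizing, we bound the contribution of $v$ by
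\[
\iint|P\times Q||\hat\psi(Q)|\,|w(K)^2-w(P)^2|\,|\hat v(P)||\hat v(K)|.
\]
The ratio $w(K)/w(P)$ and its inverse are $\ls\mu(Q)J^{4\delta}\w_Q$. By \eqref{schur}, it is therefore enough to prove
\begin{equation}\label{comm}
\mathfrak r\,|\log w(K)-\log w(P)|\ls J^{2+\delta}\w_Q^j\,\cU(Q)\,\sigma(P)^{1/2}\sigma(K)^{1/2}.
\end{equation}
We consider the terms of $\log w$ one at a time.

The increment of $\log\jb K$ is at most $|Q|/\min\{\jb P,\jb K\}$. It contributes $\ls|Q|^2\Xi(Q)\ls J^2\cU(Q)$. The increment of $\log\mu$ is at most $|Q|/\min\{\mu(P),\mu(K)\}$. By \eqref{rate} it also contributes $\ls J^2\cU(Q)$.

For $M$ no cancellation is needed. By \eqref{rate} and Lemma \ref{mult}(iii),
\[
\mathfrak r\,(|M(P)|+|M(K)|)\ls J\big(\sigma(P)+\sigma(K)\big)\cU(Q),
\]
and \eqref{split} applies.

For $G$ we use
\[
|H(x+y)-H(x)|\ls\frac{|y|}{T+|x|}\log(e+|y|/T).
\]
This follows from the mean value theorem if $|y|\le\frac12(T+|x|)$, and from \eqref{H1} otherwise. Since $|P\times Q|\le(|k_P|+|\eta_P|)|Q|$,
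\[
\mathfrak r\,|H(\eta)-H(\eta_P)|\ls J^\delta\Big(1+\frac{|k_P|}T\Big)|Q|^2\Xi(Q)\ls J^{2+\delta}\sigma(P)^{1/2}\cU(Q).
\]
By the first bound in \eqref{rate} and by \eqref{elem},
\[
\mathfrak r\,|H(\xi)-H(\xi_P)|\ls J^\delta\w_Q\Big(\frac{|k_P||\xi_Q|}{T+|\xi_P|}+|k_Q|\Big)\cU(Q)\ls J^{1+\delta}\w_Q^2\,\sigma(P)\,\cU(Q).
\]
Together with \eqref{split}, this proves \eqref{comm}.
\end{proof}

It remains to isolate the resonant part of $\cN^R$. Define
\[
\cR=\{k\ne0,\ \lambda\le t/4\},\qquad\cL=\{k\ne0,\ |K|\le t/4\}.
\]
Both sets are empty for $t<4$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac18]$ and $\chi=0$ on $[\frac14,\infty)$. Put
\[
\chi_\cR=\chi(\lambda/t)\one_{k\ne0},\qquad\chi_\cL=\chi(|K|/t)\one_{k\ne0}.
\]
If $P\in\cR$ and $Q\in\cL$, then $\mu(P)\approx|k_P|$, $|Q|<|P|$, and
\begin{equation}\label{geom}
\tfrac12|k_Q|t\le|\xi|\le\tfrac32|k_Q|t,\qquad\tfrac12|k_P|t\le|\eta|\le\tfrac32|k_P|t,\qquad|k|\le\tfrac12t .
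\end{equation}
In particular, $\cN(\chi_\cR U,\chi_\cL U)$ is a part of $\cN^R$.

\begin{lemma}\label{reaction}
For every pair $V$,
\begin{equation}\label{far}
\big|\big(\cN^R-\cN(\chi_\cR U,\chi_\cL U),V\big)_A\big|\ls a\|U\|_*\|V\|_* .
\end{equation}
Moreover,
\begin{equation}\label{NonR}
\big\||k|^{-1/2}A[\cN]\big\|_{L^2(\cR)}\ls a\w\e^{-1/2}\|U\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $k_P\ne0$ and $\chi_\cR(P)\chi_\cL(Q)\ne1$. If $k_Q=0$ or $|Q|\ge t/8$, then $|\xi_Q|\ls J^2$. Otherwise $k_Q\ne0$ and $\lambda_P\ge t/8$, so $\lambda_P\gtrsim\jb t+|\xi_P|$. Then \eqref{tT} gives
\[
\frac{|\xi_Q||k_P|}{\lambda_P}\ls J\frac{\jb t|k_P|}{\jb t+|\xi_P|}\le J\w_Q\,\sigma(P).
\]
In either case the kernel in \eqref{Rb}, multiplied by $A(K)/A(P)$, is admissible by \eqref{split}. This is also true when $k_P=0$. Hence \eqref{far} holds.

Now let $K\in\cR$. We claim that
\begin{equation}\label{claimR}
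[\cN](K)\ls|k|\int_{|K|\le2|P|}J\,\cU(Q)[U](P).
\end{equation}
For $\cT U$ and $\mathcal S$ this follows from \eqref{Tb}, \eqref{rate} and $\mu(K)\approx|k|$. For $\cN^R$ there are two cases.

If $\lambda_P\ge t/8$, then $|\xi_Q|\le|\xi|+|\xi_P|\le3\lambda_P$. Hence $|\xi_Q||k_P|/\lambda_P\le3|k_P|\ls|k|J$.

If $\lambda_P<t/8$, then $|\xi_Q|\le t/2$. This implies $|\xi_Q|\le|\eta_Q|\le J$, because $|\eta_Q|\ge t/2$ when $k_Q\ne0$.

This proves \eqref{claimR}. On $\cR$ we have $|k|\ls\w\sigma(K)\ls\w^2J^2\sigma(P)$. Now \eqref{NonR} follows from Lemma \ref{mult}, \eqref{L1} and Young's inequality.
\end{proof}

\section{Estimates of $g$ and $f$}\label{sec3}

\subsection{The normal form}
For a pair $U=(g,f)$, define
\begin{align*}
\hat\Psi&=\chi_\cR\Big(\frac{\arctan(\xi/k)}{k^2}\hat g-\frac{i\gamma\log(\lambda/t)}k\hat f\Big),\\
\hat\Phi&=\chi_\cR\Big(\frac{i\log(\lambda/t)}k\hat g-\gamma\arctan(\xi/k)\hat f\Big).
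\end{align*}
We have
\begin{equation}\label{prim}
\pa_t\arctan(\xi/k)=-\frac{k^2}{\lambda^2},\qquad\pa_t\log(\lambda/t)=-\frac{k\xi}{\lambda^2}-\frac1t .
\end{equation}
So these symbols are approximate primitives in time of those in \eqref{Ndef}. Set
\[
\cB(U,U')=\big(\{\Psi,\chi_\cL g'\}+\gamma\{\Phi,\chi_\cL f'\},\ \{\Psi,\chi_\cL f'\}\big),
\]
and
\[
B=\cB(U,U),\qquad V=U+B,\qquad D=\|\mathfrak d^{1/2}A[V]\|.
\]
By \eqref{geom}, $\hat B$ vanishes on $\cR\cup\cL$. Therefore
\begin{equation}\label{UV}
\hat V=\hat U\quad\text{on }\cR\cup\cL .
\end{equation}

Let $\ell=\one_\cR\log(t/\lambda)$, so that $\ell\ge1$ on $\cR$. For $F_1,F_2\ge0$, put
\[
\cI(F_1,F_2)(K)=\int_{P\in\cR,\ Q\in\cL}\ell(P)F_1(P)\,|k_Q|F_2(Q).
\]
We have $\mu|\hat\Psi|+|\hat\Phi|\ls\ell[U]/|k|$. Also $|P\times Q|\ls t|k_P||k_Q|$ on $\cR\times\cL$. Hence, for any two pairs,
\begin{equation}\label{Bb}
[\cB(U,U')]\ls t\,\cI([U],[U']).
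\end{equation}

\begin{lemma}\label{normal}
The following estimates hold:
\begin{gather}
\big\||k|^{1/2}\ell A[U]\big\|\ls\e^{-1}D,\qquad\big\|(\sigma^{1/2}+\mu\sigma^{-1/2})A[B]\big\|\ls\e^3D,\label{N1}\\
\|U\|_*\ls D,\qquad\|\jb K^{-\delta}A[U]\|\ls\|V\|_A .\label{N2}
\end{gather}
Moreover, for $F_1,F_2\ge0$,
\begin{align}
\int A^2\cI(F_1,F_2)[V]&\ls\w\e^{-1}D\,\|\ell AF_1\|\,\|J^{1+4\delta}F_2\|_{L^1(\cL)},\label{I1}\\
\int A^2\cI(F_1,F_2)[V]&\ls\w\e^{-1}D\,\||k|^{-1/2}AF_1\|_{L^2(\cR)}\|J^{\frac32+5\delta}F_2\|_{L^1(\cL)}.\label{I2}
\end{align}
\end{lemma}

\begin{proof}
Let $P\in\cR$ and $Q\in\cL$. Then $\ell(P)^2\ls(t/\lambda_P)^{2\delta}$, and
\[
\dist(z_P,\mathbb Z)\le\frac{\lambda_P}t,\qquad\dist(z,\mathbb Z)\le\frac{|\xi_P|+|\eta_Q|}t\le\frac{2\lambda_PJ}t .
\]
Also $|z_P|\approx|z|\approx|k_P|$, $\jb{z_P-k_P}\approx1$ and $\jb{z-k}\approx|k_Q|$. Therefore
\begin{equation}\label{rho}
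|k_P|\ell(P)^2\ls\e^{-2}\rho(P),\qquad|k_P|\ell(P)^2\ls\e^{-2}J^{1+2\delta}\rho(K).
\end{equation}
The first inequality and \eqref{UV} give the first bound in \eqref{N1}. The second inequality, Lemma \ref{mult}(ii) and Young's inequality give \eqref{I2}. Estimate \eqref{I1} follows from Young's inequality and $\|V\|_A\le\e^{-1/2}D$.

By \eqref{geom},
\[
\mu(K)\ls|k_P||k_Q|,\qquad\mu(K)\ls\w|k_Q|\sigma(K),\qquad\sigma(K)\ls\w^2|k_P||k_Q|.
\]
Thus $(\sigma^{1/2}+\mu\sigma^{-1/2})(K)\ls\w|k_P|^{1/2}|k_Q|$. By \eqref{Bb} and \eqref{L1}, the second norm in \eqref{N1} is
\[
\ls t\w^2\big\||k|^{1/2}\ell A[U]\big\|\,\|J^{2+4\delta}\cU\|_{L^1(\cL)}\ls aT\e^3D .
\]
Since $U=V-B$ and $\sigma_*\ls\mathfrak d$, we obtain $\|U\|_*\ls D$.

Finally, $\ell(P)\le\log t\ls\jb K^\delta$ by \eqref{geom}. So \eqref{UV}, \eqref{Bb} and \eqref{L1} give $\|\jb K^{-\delta}A[B]\|\ls aT\|V\|_A$, which completes the proof of \eqref{N2}.
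\end{proof}

\subsection{The energy estimate}

\begin{proposition}\label{energy}
Assume \eqref{boot} with $aT$ sufficiently small. Then $\|V(t)\|_A\ls\epsilon$.
\end{proposition}

\begin{proof}
Differentiating $V$ and using \eqref{sys}, we find
\begin{equation}\label{Veq}
\begin{aligned}
\pa_tV-\nu\Delta_LV={}&-\cT V+\cT B-\mathcal S-\big(\cN^R-\cN(\chi_\cR U,\chi_\cL U)\big)\\
&+\mathcal E_1+\mathcal E_2-\cB(U,\cN)-\cB(\cN,U).
\end{aligned}
\end{equation}
Here, with $\dot\cB$ denoting the operator obtained by differentiating the symbol of $\cB$ in time,
\begin{align*}
\mathcal E_1&=\dot\cB(U,U)-\cN(\chi_\cR U,\chi_\cL U),\\
\mathcal E_2&=\nu\big(\cB(\Delta_LU,U)+\cB(U,\Delta_LU)-\Delta_LB\big).
\end{align*}
We show that the inner product with $V$ of each term on the right of \eqref{Veq} is $O(aD^2)$.

For the first, third and fourth terms this follows from Lemmas \ref{transport} and \ref{reaction}, because $\|U\|_*+\|V\|_*\ls D$.

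\emph{The term $\cT B$.} By \eqref{rate} and Lemma \ref{mult}(iii),
\[
\mathfrak r\ls J^2\w_Q\,\cU(Q)\,\sigma(K)^{1/2}\,(\mu\sigma^{-1/2})(P).
\]
Hence \eqref{Tb}, \eqref{L1} and \eqref{N1} give
\[
|(\cT B,V)_A|\ls a\|\mu\sigma^{-1/2}A[B]\|\,\|\sigma^{1/2}A[V]\|\ls aD^2 .
\]

\emph{The term $\mathcal E_1$.} By \eqref{prim}, the principal part of $\dot\cB(U,U)$ is exactly $\cN(\chi_\cR U,\chi_\cL U)$. What is left comes from the term $1/t$ in \eqref{prim} and from the derivatives of the cutoffs. These satisfy $|\pa_t\chi_\cR|\ls|k|/t$ and $|\pa_t\chi_\cL|\ls1/t$. As in \eqref{Bb}, we get
\[
[\mathcal E_1]\ls\cI(|k|[U],[U]).
\]
By \eqref{I2}, \eqref{N1} and \eqref{L1}, its contribution is $\ls a\e^2D^2$.

\emph{The term $\mathcal E_2$.} Its symbol is that of $\cB$ multiplied by
\[
\nu(\lambda^2-\lambda_P^2-\lambda_Q^2)=2\nu(k_Pk_Q+\xi_P\xi_Q)=O(\nu t^2|k_Q|).
\]
Thus $[\mathcal E_2]\ls\w^3\cI([U],|k|[U])$. By \eqref{I1}, \eqref{N1} and \eqref{L1}, its contribution is $\ls a\e^2D^2$.

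\emph{The term $\cB(U,\cN)$.} By Lemma \ref{ell},
\[
[\cN]\ls(\jb\cdot\,\cU)*(\jb\cdot\,\cU).
\]
For an output frequency in $\cL$, at least one of the two factors is a nonzero mode. So $\w^j\|J^{1+4\delta}[\cN]\|_{L^1(\cL)}\ls a^2\e^4$. By \eqref{Bb}, \eqref{I1} and \eqref{N1}, the contribution is $\ls a^2TD^2$.

\emph{The term $\cB(\cN,U)$.} By \eqref{Bb}, \eqref{I2}, \eqref{NonR} and \eqref{L1}, the contribution is
\[
\ls t\,\w\e^{-1}D\cdot a\w\e^{-1/2}D\cdot\|J^{\frac32+5\delta}\cU\|_{L^1(\cL)}\ls a^2TD^2 .
\]

For each $K$ the weight $A$ is absolutely continuous in time, and $\pa_t\mu\le0$. So Lemma \ref{mult}(i) gives, in integrated form and for some $c_1>0$,
\[
\frac d{dt}\|V\|_A^2+\frac{c_1}TD^2\le CaD^2 .
\]
If $aT\le c_1/C$, then $\|V\|_A$ is nonincreasing. At $t=0$ we have $V=U$ and $\mu=\jb K$. Hence $\|V(0)\|_A\ls\|g(0)\|_{H^{m-1}}+\|f(0)\|_{H^m}\ls\epsilon$.
\end{proof}

\subsection{Decay of the nonzero modes}

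\begin{proposition}\label{decay}
Assume \eqref{boot} with $aT$ sufficiently small, and let $Z=(g_{\ne},\pa_Xf)$. Then
\[
\|Z(t)\|\ls\epsilon e^{-t/(20T)},\qquad\|u^1_0(t)\|\ls\epsilon+a^2T .
\]
\end{proposition}

\begin{proof}
The equation for $\pa_Xf$ is
\[
(\pa_t-\nu\Delta_L)\pa_Xf+\{\psi,\pa_Xf\}+\{\pa_X\psi,f\}=0 .
\]
Therefore $\pa_tZ+u_0^1\pa_XZ-\nu\Delta_LZ=F$, where $F$ contains two kinds of terms. To estimate them, note that \eqref{Ndef} gives
\[
k^2|\hat\psi|+|k||\hat\phi|+|\hat f|\ls|\hat Z|\qquad\text{for }k\ne0 .
\]

The terms with a zero-mode factor are bounded multiples of
\[
\pa_X\psi\,\pa_Yg_0,\qquad\pa_X\phi\,\pa_Yf_0,\qquad g_0\,\pa_Xf,\qquad\pa_X^2\psi\,\pa_Yf_0 .
\]
By \eqref{L1}, their $L^2$ norms are $\ls a\|Z\|$.

The other terms are brackets of two functions whose Fourier transforms are $O(|\hat Z|)$. By the embedding $H^{1/2}\subset L^4$, their $L^2$ norms are
\[
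\ls\|Z\|_{H^{3/2}}^2\le\|Z\|\,\|Z\|_{H^3}\ls a\|Z\|.
\]
Thus $\|F\|\ls a\|Z\|$.

For $k\ne0$, let $\mathsf m=\pi+\arctan(\xi/(kT))\in[\frac\pi2,\frac{3\pi}2]$. Then
\[
2\nu\lambda^2\mathsf m-\pa_t\mathsf m\ge\frac1T\Big(\frac{\xi^2}{k^2T^2}+\frac1{1+\xi^2/(kT)^2}\Big)\ge\frac1T,\qquad|k\,\pa_\eta\mathsf m|\le1 .
\]
After symmetrization, the term $u_0^1\pa_XZ$ contributes $\ls\|\eta\hat u_0^1\|_{L^1}\|Z\|^2\ls a\|Z\|^2$. Hence
\[
\frac d{dt}\int\mathsf m|\hat Z|^2\le-\Big(\frac1T-Ca\Big)\int|\hat Z|^2\le-\frac1{3\pi T}\int\mathsf m|\hat Z|^2 .
\]
Since $6\pi<20$, the first estimate follows.

The averaged momentum equation is
\[
(\pa_t-\nu\pa_Y^2)u_0^1=-\{\psi_{\ne},\gamma f_{\ne}-\phi_{\ne}\}_0 .
\]
Its right side has $L^2$ norm $\ls\|Z\|_{H^{3/2}}^2\ls a^2\e^{10}$. Integrating in time gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Assume \eqref{boot}. Since $s-3\delta=r+\delta$, Proposition \ref{energy}, \eqref{N2} and Lemma \ref{mult}(ii) give
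\[
\big\|\w_K^{-2\delta}\jb K^{r+\delta}[U]\big\|\ls\epsilon .
\]
With Proposition \ref{decay}, this bounds the first norm in \eqref{boot} by $C(\epsilon+a^2T)$.

For the nonzero modes we interpolate with $\|\jb K^{-1}[U]\|_{L^2(k\ne0)}\ls\|Z\|$. The exponent of this lower norm is $\delta/(4+7\delta)\ge\delta/5$. Therefore
\[
\|\jb K^r\cU\|_{L^2(k\ne0)}\ls\epsilon\w e^{-\delta t/(100T)}=\epsilon\w\e^6\ls\epsilon\e^5 .
\]
Choose $a=C_0\epsilon$ with $C_0$ large, and then choose $\epsilon_0$ small. Then \eqref{boot} holds at $t=0$, and it improves itself by a factor $\frac12$. By continuity it holds for all $t\ge0$.

Recall that $\theta=\gamma f$, $\gamma\epsilon=\epsilon_\theta$ and $\hat\omega=\hat g-i\gamma\xi\hat f$. This gives \eqref{est0} and \eqref{estED}. For $k\ne0$,
\[
|\hat u^1|\le\frac{|\hat g|}\lambda+\gamma|\hat f|,\qquad|\hat u^2|\le\frac{|k|}\lambda\Big(\frac{|\hat g|}\lambda+\gamma|\hat f|\Big),\qquad\frac1\lambda\le\frac{|k|}\lambda\ls\frac{\jb K}{\jb t}.
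\]
These inequalities give \eqref{estID}.
\end{proof}

\begin{remark}\label{orderone}
Take $u_\ini=0$ and $\theta_\ini=\epsilon\theta_*$, where $\|\theta_*\|_{H^m}=1$ and $\theta_*$ has zero $x$-average. By \eqref{boot}, $\|\pa_tf\|\ls\nu\jb t^2\epsilon+\epsilon^2$. Hence, at $t=c'T$ with $c'=c'(\theta_*)$ small, $\|f_{\ne}\|\ge\frac12\epsilon\|\theta_*\|$. At that time, for small $\nu$,
\[
\|\omega\|\ge t\|\pa_Xf\|-\|\pa_Yf\|-\|g\|\ge\tfrac14c'\|\theta_*\|\,\epsilon\nu^{-1/3}.
\]
So the term $t\epsilon_\theta$ in \eqref{estED} cannot be omitted.
\end{remark}

\section{Echo chains above the threshold}

In this section we prove Theorem \ref{thm2}. Constants may depend on $m$ and $\kappa$, and $T$ is large. Let $b=\kappa/(12m)$, and fix an integer $N\ge m/b$. Put
\begin{gather*}
R=T^b,\qquad L=\log T,\qquad S=RL^2,\qquad\tau=R^6,\qquad t_1=R^{12},\\
\varepsilon=R/T,\qquad\zeta=T^{-1}R^{-N-6}.
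\end{gather*}
Note that $t_1\le T^{1/6}$. There will be $N-1$ echoes, each of which multiplies the amplitude by about $R$.

\subsection{The initial data}
We solve \eqref{sys} with $\gamma=1$ on $[t_1,T]$. Since \eqref{pert} is autonomous, this gives a solution of \eqref{pert} at the time $t-t_1$.

Fix an even function $0\le\varphi\in C_c^\infty(-1,1)$ with $\int\varphi=1$. At $t=t_1$, prescribe
\[
\hat g(\pm1,\eta)=-\varepsilon\varphi(\eta),\qquad\hat g(\pm N,\eta)=\zeta\varphi(\eta\mp T),
\]
and let all other modes vanish. Take either $\hat f=0$, which means $\theta_\ini=0$, or $\hat f=\hat g/(i\xi)$, which means $u_\ini=0$.

At time $t_1$ the two parts of the data have $\lambda\approx|\xi|\approx t_1$ and $\lambda\approx|\xi|\approx T$, respectively. Thus, in both cases,
\begin{equation}\label{size}
\|u_\ini\|_{H^m}+\|\theta_\ini\|_{H^m}\ls\varepsilon t_1^m+\zeta T^m\ls T^{-1}R^{12m+1}.
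\end{equation}
The right side is $o(\nu^{1/3-\kappa})$.

Let $U^b=(g^b,f^b)$ be the solution of $\pa_tU^b=\nu\Delta_LU^b$ whose data are the modes $k=\pm1$. Then
\[
-\hat g^b(t,\pm1,\eta)\approx\varepsilon\varphi(\eta),\qquad|\hat f^b(t,\pm1,\eta)|\ls\varepsilon\varphi(\eta)/t_1\qquad(t_1\le t\le T).
\]
The difference $W=U-U^b=(g_W,f_W)$ solves
\begin{equation}\label{Weq}
\pa_tW-\nu\Delta_LW=-\mathcal MW-\mathcal F,
\end{equation}
where
\begin{align*}
\mathcal MW&=\big(\{\Delta_L^{-1}\one_{|\xi|\le t/4}\,g_W,\ g^b\},\ 0\big),\\
\mathcal F&=\big(\cN(W,U^b)-\mathcal MW\big)+\cN(W,W)+\cN(U^b,W)+\cN(U^b,U^b).
\end{align*}

We argue on the Friedrichs approximations, in which the nonlinearity is cut off to $|K|\le n$ with $n>4T$. All the norms below are then finite, and all estimates are uniform in $n$. The final lower bound passes to the limit $n\to\infty$.

\subsection{An upper bound}
For a pair $U=(g,f)$, put $[U]_\tau=|\hat g|+\tau\jb k|\hat f|$. Define
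\[
|K|_*=|k|+\frac{|\eta|}T,\qquad\Theta=\frac1T+\frac{|k|}\lambda,\qquad\varsigma=1+\frac{\one_{k=0}}{|\eta|}.
\]
The modes which are well past their critical time form the set
\[
\mathcal P(t)=\{k\ne0,\ \sgn(k)\xi\le-t/2\},
\]
which increases with $t$. For a function $\Lambda(t)\in[1,2]$ to be chosen, let
\[
w=S^{|k|-2\one_{\mathcal P(t)}}\exp\Big(\Lambda(t)|K|_*-\frac1L\int_{t_1}^t\Theta\,dt'\Big).
\]
Since $\int_0^T\Theta\,dt\ls L$ uniformly in $K$, the last term in the exponent is bounded. We use the norms
\[
\X=\int w\varsigma[W]_\tau,\qquad\X_1=\int w\varsigma\Theta[W]_\tau,\qquad\X_*=\int w\varsigma|K|_*[W]_\tau .
\]

\begin{proposition}\label{upper}
There is a choice of $\Lambda$ for which
\begin{gather}
\sup_{t_1\le t\le T}\X+\frac1L\int_{t_1}^T\X_1\,dt\ls\zeta S^N,\label{Xb}\\
\int_{t_1}^T\!\!\int S^{|k|}[\mathcal F]_\tau\,dK\,dt\le\zeta R^{N-1}.\label{Fb}
\end{gather}
\end{proposition}

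\begin{proof}
For any two pairs $U,U'$, formula \eqref{Ndef} gives
\[
[\cN(U,U')]_\tau(K)\ls\int|P\times Q|\,\Xi_\tau(P)[U']_\tau(Q),
\]
where
\begin{equation}\label{Xit}
\Xi_\tau=\jb k|\hat\psi|+\frac{|\hat\phi|}\tau\ls\Big(\frac{\jb k}{\lambda^2}+\frac1{\tau\lambda}\Big)[U]_\tau\ls\frac\varsigma\lambda[U]_\tau .
\end{equation}
For $t\le T$ we have $|\xi_Q|\le T|Q|_*$. If $k=0$, then $|P\times Q|=|k_P||\eta|$ and $|k_P|=|k_Q|$. Hence, in all cases,
\begin{equation}\label{cross}
\varsigma(K)|P\times Q|\le2T|Q|_*\,\lambda_P\Theta(P).
\end{equation}
In general $w(K)\ls S^4w(P)w(Q)$. If $Q$ lies in the Fourier support of $U^b$, then $w(K)\ls S^3w(P)$, and likewise with $P$ and $Q$ exchanged.

\emph{The main term.} Here $|\xi_P|\le t/4$, so $P\notin\mathcal P(t)$. Also $k_Q=\pm1$ and $|\eta_Q|\le1$. There are two possibilities. Either $|k|=|k_P|-1$, or $|k|=|k_P|+1$ and
\[
\sgn(k)\xi\le\tfrac14t+1-t\le-\tfrac12t,
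\]
so that $K\in\mathcal P(t)$. In both cases $w(K)\ls S^{-1}w(P)$. By \eqref{Xit} and \eqref{cross},
\[
\int w\varsigma[\mathcal MW]_\tau\ls\frac{\varepsilon T}S\X_1=L^{-2}\X_1 .
\]

\emph{The rest of $\cN(W,U^b)$.} The part of the stream function $\psi$ of $W$ which does not enter $\mathcal M$ has Fourier transform at most
\[
\one_{|\xi|>t/4}\frac{|\hat g_W|}{\lambda^2}+\frac{|\hat f_W|}\lambda\ls\frac{[W]_\tau}{\tau\lambda}.
\]
The remaining terms contain $f^b$, and $[(0,f^b)]_\tau\ls\varepsilon\varphi/\tau$. So a factor $\tau^{-1}$ is gained in every term, and the contribution is $\ls S^3R\tau^{-1}\X_1$.

\emph{The other terms.} By \eqref{Xit} and \eqref{cross}, $\cN(W,W)$ contributes $\ls S^4T\X_1\X_*$.

If $P$ lies in the Fourier support of $U^b$, then $\varsigma(K)|P\times Q|\le2T|Q|_*$. Moreover, for $U^b$ we have $\Xi_\tau\ls\varepsilon\varphi/(\tau t)$. Hence $\cN(U^b,W)$ contributes $\ls S^3R(\tau t)^{-1}\X_*$.

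In $\cN(U^b,U^b)$ we have $\varsigma(K)|P\times Q|\ls1$ and $w(K)\ls S^2$. Its contribution is $\ls S^2\varepsilon^2/t$, whose time integral is at most $T^{-3/2}$.

Put $\mathsf h=S^4T\X_1+S^3R/(\tau t)$. Since $S^3R/\tau=L^6R^{-2}$, we have shown, in integrated form, that
\[
\X'+\frac1L\X_1-\Lambda'\X_*\le CL^{-2}\X_1+C\mathsf h\X_*+CS^2\varepsilon^2/t .
\]
Define $\Lambda$ by the differential equation $\Lambda'=-C\mathsf h$, $\Lambda(t_1)=2$. We have $\X(t_1)\ls\zeta S^N$ and $T^{-3/2}\le\zeta S^N$. So \eqref{Xb} holds as long as $\Lambda\ge1$. On that interval,
\[
\int\mathsf h\,dt\ls S^4TL\,\zeta S^N+S^3RL/\tau\ls R^{-2}L^{2N+9}=o(1).
\]
Hence $\Lambda\ge1$ on all of $[t_1,T]$.

For \eqref{Fb} we repeat the estimates of $\mathcal F$ with the output weight $S^{|k|}$. Since $\Lambda\ge1$, we have $S^{|k_Q|}\jb{|Q|_*}\ls S^2w(Q)$. So $\X_*$ can be replaced by $\X$, and
\[
\int S^{|k|}[\mathcal F]_\tau\ls S^3R\tau^{-1}\X_1+\mathsf h\X+S^2\varepsilon^2/t .
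\]
The time integral of the right side is $\ls\zeta R^{N-2}L^{4N+9}+T^{-3/2}=o(\zeta R^{N-1})$.
\end{proof}

\subsection{The chain}
For $0\le k\le N+1$, write
\[
g_k(t,\eta)=\hat g_W(t,k,\eta),\qquad s_k=\frac T{k+1/2},\qquad I_k=\{|\eta-T|\le N+k\}.
\]

\begin{proposition}\label{chain}
We have $\int_{I_1}|g_1(T,\eta)|\,d\eta\gtrsim\zeta R^{N-1}$.
\end{proposition}

\begin{proof}
Let $\eta'\in I_{N+1}$, $0\le l\le N+1$ and $t\le T$. The condition $|\eta'-lt|\le t/4$ forces $l\ge1$ and $s_l<t<s_{l-1}$.

Now let $1\le k\le N$, $\eta\in I_k$ and $t\le\min\{s_{k-1},T\}$. By the preceding observation, the mode $k-1$ does not yet contribute to $\mathcal MW$ at $(k,\eta)$. So \eqref{Weq} reads
\begin{equation}\label{gk}
\pa_tg_k+\nu\lambda^2g_k=\mathcal K_kg_{k+1}-\hat{\mathcal F}^1,
\end{equation}
where $\mathcal F^1$ is the first component of $\mathcal F$ and, with $l=k+1$,
\[
\mathcal K_kF(\eta)=\int_{|\eta'-lt|\le t/4}\frac{l(\eta-\eta')+\eta'}{l^2+(\eta'-lt)^2}\,|\hat g^b(t,-1,\eta-\eta')|\,F(\eta')\,d\eta' .
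\]
This kernel is nonnegative, and it vanishes unless $\eta'\in I_{k+1}$ and $s_{k+1}<t<s_k$. Its numerator is comparable to $T$, so its time integral is comparable to $R\varphi(\eta-\eta')$. At the frequencies considered here, the viscous factors $\exp(-\nu\int\lambda^2\,dt)$ are bounded below, because $\nu T^3=1$.

Let $\tilde g_N$ solve $\pa_t\tilde g_N+\nu\lambda^2\tilde g_N=0$ with the data $\zeta\varphi(\eta-T)$. For $k<N$, let $\tilde g_k$ solve
\[
\pa_t\tilde g_k+\nu\lambda^2\tilde g_k=\mathcal K_k\tilde g_{k+1},\qquad\tilde g_k(t_1)=0 .
\]
Then $\tilde g_k\ge0$, and it is supported in $\{|\eta-T|\le N+1-k\}\subset I_k$. On $[s_{k+1},s_k]$ we have $\tilde g_{k+1}(t,\eta')\gtrsim\tilde g_{k+1}(s_{k+1},\eta')$. Downward induction on $k$ therefore gives
\begin{equation}\label{lower}
\int\tilde g_k(t,\eta)\,d\eta\gtrsim\zeta R^{N-k}\qquad\text{for }s_k\le t\le T .
\end{equation}

We compare $g_k$ with $\tilde g_k$ through
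\[
d_k=\int_{I_k}\ \sup_{t_1\le t\le\min\{s_{k-1},T\}}|g_k-\tilde g_k|\,d\eta .
\]
The frequencies $P$ which enter $\mathcal K_Ng_{N+1}$ are not in $\mathcal P(t)$, so $w(P)\gtrsim S^{N+1}$ there. By \eqref{gk} and Proposition \ref{upper},
\[
d_N\ls RS^{-N-1}\int_{t_1}^T\X_1\,dt+S^{-N}\zeta R^{N-1}\ls\frac\zeta L .
\]
For $k<N$, \eqref{gk} and \eqref{Fb} give
\[
d_k\ls Rd_{k+1}+S^{-k}\zeta R^{N-1}.
\]
Hence $d_k\ls\zeta R^{N-k}/L$ for $1\le k\le N$. Since $s_1<T<s_0$, the proposition follows from \eqref{lower} with $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
At $t=T$, $k=1$ and $\eta\in I_1$, we have $\hat U^b=0$ and $|\xi|\le N+1$. So \eqref{Ndef} gives
\[
|\hat u^2|=|\hat\psi|\gtrsim|g_1|-(N+1)|\hat f_W|.
\]
By \eqref{Xb} and $w\gtrsim S^{-1}$,
\[
\int_{I_1}|\hat f_W|\ls\tau^{-1}\zeta S^{N+1}=o(\zeta R^{N-1}).
\]
The interval $I_1$ has bounded length. Hence Proposition \ref{chain} and the Cauchy--Schwarz inequality yield, at the physical time $t_\nu=T-t_1$,
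\[
\|u^2(t_\nu)\|_{L^2}\gtrsim\zeta R^{N-1}=T^{-1}R^{-7}.
\]
Since $7b<3\kappa$, the left side exceeds $\nu^{1/3+\kappa}$ for small $\nu$. Together with \eqref{size}, this proves the theorem.
\end{proof}

\end{document}
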